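\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newtheorem{conj}{Conjecture}
\newtheorem{open}{Open question}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]

\newcommand{\Q}{\mathcal{Q}}
\newcommand{\HP}{\mathcal{H}}
\newcommand{\Di}{\mathcal{D}}
\newcommand{\Ball}{\mathfrak{B}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\W}{\mathsf{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SLE}{\mathrm{SLE}}
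\DeclareMathOperator{\cost}{cost}

\title{Self-Attracting and Adsorbing Walks\\ on Random Quadrangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider an annealed self-avoiding walk on a random quadrangulation of the half-plane. The walk receives a weight $u$ for each contact with itself and a weight $y$ for each visit to the right half of the boundary. For every attraction $1\le u<5/3$, that is, all the way up to the collapse point, we show that it adsorbs at $y=9/5$ and we identify its scaling limit in conformal coordinates. The limit is chordal $\SLE_{8/3}$ when $y<9/5$, and $\SLE_{8/3}(-4/3)$ on the whole adsorption line. We take as input the recent convergence of uniformized uniform planar maps, and prove that the limiting conformal structure is preserved when such maps are glued along an irregular seam.
\end{abstract}

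\section*{Introduction}

Consider a long planar polymer that attracts itself and is attracted by a wall. As long as both attractions stay below their thresholds, they should be invisible at large scales, and the polymer should converge to $\SLE_{8/3}$, as is conjectured for the plain self-avoiding walk \cite{LSW04}. Self-attraction should matter only from the collapse point (or $\theta$-point) onwards \cite{DS,dH}. The wall should matter from the adsorption (or special) transition onwards. At that transition a polymer of length $n$ is predicted to touch the wall about $\sqrt n$ times and to follow a different conformally invariant law \cite{BEG,BY}. On Euclidean lattices both scaling limits are open problems. In this paper we establish them on random quadrangulations.

\medskip
\textsc{The model.} Let $\mathfrak q$ be a finite planar quadrangulation with a simple boundary, and let $\W$ be a self-avoiding path of length $n\ge 2$ between two boundary vertices. These vertices cut the boundary into a \emph{left wall} and a \emph{right wall}. We require that $\W$ meet the left wall only at its endpoints. A \emph{contact} is an edge of $\mathfrak q$ which is not on $\W$ but has both endpoints on $\W$. A \emph{visit} is a vertex of $\W$, other than an endpoint, on the right wall. We give the pair $(\mathfrak q,\W)$ the weight
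\begin{equation}\label{eq:weight}
12^{-\#\text{faces}}\,\Big(\frac29\Big)^{\text{perimeter}/2}\,u^{\#\text{contacts}}\,y^{\#\text{visits}} .
\end{equation}
The first two factors are the critical weights of pure gravity. Normalizing at fixed $n$ gives a random decorated map $\Q_n^{u,y}$, rooted at the first step of the walk.

To draw a quadrangulation in the plane, we replace each face by four unit equilateral triangles meeting at its centre. This turns the map into a Riemann surface, to which the uniformization theorem applies.

\medskip
\textsc{Results.} We first locate the transition. It does not depend on $u$.

\begin{theorem}[Adsorption line]\label{thm:line}
Let $1\le u<5/3$. As $n\to\infty$, the number of visits in $\Q_n^{u,y}$ is tight if $y<9/5$, of order $\sqrt n$ if $y=9/5$, and of order $n$ if $y>9/5$. For $0\le y\le 9/5$, the map $\Q_n^{u,y}$ converges locally in distribution to a quadrangulation of the half-plane $\Q_\infty^{u,y}$ carrying an infinite self-avoiding walk $(\W_s)_{s\ge0}$.
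\end{theorem}

We shall see that the surface of $\Q_\infty^{u,y}$ is almost surely conformally equivalent to the closed upper half-plane $\overline\HH$. Let $\Phi_n$ be the conformal equivalence sending $\W_0$ to $0$ and the $n$-th vertex of the left wall to $-1$. Our main result is the following.

\begin{theorem}[Conformal scaling limit]\label{thm:main}
Let $1\le u<5/3$ and $0\le y\le 9/5$, and put $\m=(3-u)/(5-3u)$. Then
\[
\big(\Phi_n(\W_{\m nt})\big)_{t\ge0}\ \xrightarrow[n\to\infty]{(d)}\ (\eta(t))_{t\ge0},
\]
uniformly on $[0,\infty)$ for the spherical metric, where $\eta$ is
\begin{itemize}
\item a chordal $\SLE_{8/3}$ from $0$ to $\infty$ if $y<9/5$;
\item a chordal $\SLE_{8/3}(-4/3)$ from $0$ to $\infty$, with force point at $0^+$, if $y=9/5$.
\end{itemize}
The curve is parametrized by its quantum length in an independent $\sqrt{8/3}$-quantum wedge, embedded so that $[-1,0]$ has length one. The wedge has weight $4$ in the first case and $8/3$ in the second.
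\end{theorem}

Thus self-attraction changes nothing but the speed $\m$. The restriction formulas of \cite{LSW03} turn the theorem into explicit limits.

\begin{cor}[Boundary exponents]\label{cor:restriction}
For $0<s<1$, the probability that $\Phi_n(\W)$ avoids the disc of radius $s$ centred at $-1$ tends to $(1-s^2)^{5/8}$ if $y<9/5$, and to $(1-s^2)^{1/8}$ if $y=9/5$.
\end{cor}

The exponent $1/8$ is the one predicted by Batchelor and Yung \cite{BY} for a walk started between an ordinary and a special boundary. The critical curve has dimension $4/3$ and meets the wall in a set of dimension $2/3$ \cite{MW}. The ratio of these dimensions is the predicted Euclidean crossover exponent $1/2$.

\medskip
\textsc{Techniques.} We cut the map along the walk and expand the interaction. Each side then consists of pure-gravity \emph{cores}, whose boundary edges carry subcritical trees of smaller maps. The cores converge to Brownian surfaces, and these can be conformally welded into the curves of Theorem~\ref{thm:main} \cite{Sh,DMS}. The difficulty is to show that the discrete gluing converges to this welding. The two sides touch only through the trees, with random shifts, and the seam might be an insulator in the limit.

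We rule this out by a renormalization argument that needs no moment estimates. To cross the seam at one scale, we try three distant places at a smaller scale. If two of them can be crossed cheaply, one of those two carries at most half of the Dirichlet energy, and this gain pays for the change of scale. It follows that any limit of the embeddings has boundary values that agree almost everywhere along the seam. We do not know at that stage that the limit is continuous, so we adapt the removability argument of Jones and Smirnov \cite{JS} to this weaker matching.

\medskip
\noindent\textbf{Remark:} Polymers on random lattices go back to Duplantier and Kostov \cite{DK}. Their collapse and their boundary transitions were studied through matrix models in \cite{Da} and \cite{BHK}. The closest rigorous work concerns the walk \emph{without} interaction: Caraceni and Curien \cite{CC} built it by gluing half-planes, and Gwynne and Miller \cite{GM3} proved that it converges to $\SLE_{8/3}$ on Liouville quantum gravity as a curve-decorated metric space. We do not use the latter theorem. On deterministic lattices, the adsorption point is known for the honeycomb lattice \cite{BBDDG}, and weak self-attraction is known to be irrelevant for spread-out walks in dimension at least five \cite{HH}. Our starting point is the convergence of uniformized uniform maps of the sphere. It is proved in the recent preprint \cite{OAI} and stated below as Theorem~\ref{thm:A}. Theorem~\ref{thm:main} depends on that preprint, while Theorem~\ref{thm:line} does not.

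\tableofcontents

\section{Annealed interacting walks on quadrangulations}

\subsection{Quadrangulations with a boundary}

All boundaries are simple. We count the single edge as a \emph{trivial} quadrangulation with perimeter $2$ and no face. The number of rooted quadrangulations with $N$ faces and perimeter $2p$ is equivalent to $C_p12^NN^{-5/2}$ as $N\to\infty$, where $C_p\sim c\sqrt p\,(9/2)^p$. With a weight $1/12$ per face, the total weight at perimeter $2p$ is
\[
Z(p)=2\Big(\frac23\Big)^p\frac{(3p-3)!}{p!\,(2p-1)!}\ \sim\ c'p^{-5/2}\Big(\frac92\Big)^p ,
\]
see \cite{BG} or \cite[Section 1.1]{CC}. Normalizing gives the \emph{Boltzmann quadrangulation} $\Di_p$. With $b=\sqrt{2/9}$ we have
\begin{equation}\label{eq:sums}
\sum_{p\ge1}Z(p)b^{2p}=\frac13,\qquad \sum_{p\ge1}(2p-1)Z(p)b^{2p}=\frac59 .
\end{equation}
Indeed $Z(k+1)b^{2k+2}=\frac{2}{2k+1}\binom{3k}{k}\int_0^{4/27}t^k\,dt$. For $t=s(1-s)^2$ and $s<1/3$, the series $\sum\frac1{2k+1}\binom{3k}{k}t^k$ and $\sum\binom{3k}kt^k$ equal $1/(1-s)$ and $1/(1-3s)$. The two sums are therefore $2\int_0^{1/3}(1-3s)\,ds$ and $2\int_0^{1/3}(1-s)\,ds$.

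Let $\HP$ be the uniform infinite half-planar quadrangulation with a simple boundary. For a boundary edge $e$, let $\Ball_r(e)$ be the union of the faces having a vertex within distance $r$ of the tail of $e$. We record with it the positions, relative to $e$, of the boundary edges it contains. Its \emph{hull} is obtained by filling in the finite components of its complement. We use three facts.

\begin{enumerate}
\item[(H1)] The laws of $\HP$ and $\Di_p$ are invariant under reflection and under moving the root along the boundary. The complement of a hull in $\HP$ is a copy of $\HP$ independent of that hull \cite[Section 2.2]{CC}.
\item[(H2)] For every $\eps>0$ there is $C$ such that, for all $r\ge 1$, with probability at least $1-\eps$, the ball $\Ball_r(e)$ of $\HP$ meets the boundary only within $Cr^2$ edges of $e$. This is the fence estimate of \cite[Section 2.5]{CC}.
\item[(H3)] For every $\eps>0$ there is $\alpha>0$ such that, for large $p$, one can couple $\Di_p$ and $\HP$ so that their balls of radius $\alpha\sqrt p$ around the root agree with probability at least $1-\eps$ \cite[Section 4]{GM2}.
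\end{enumerate}

\subsection{Beads, cores and decorations}

A \emph{bead} is a quadrangulation whose boundary is split into $\ell\ge1$ consecutive walk edges and $m\ge1$ wall edges. Cutting $(\mathfrak q,\W)$ along $\W$ leaves one bead with $\ell=n$ on the left. On the right it leaves a chain of beads, separated by the visits, whose values of $\ell$ add up to $n$. A step along the wall gives a trivial bead. This correspondence is a bijection, and each contact belongs to exactly one bead.

Put $w=u-1$ and $x=b(1-w/2)$, and give a bead the weight
\[
x^\ell\, b^m\,12^{-\#\text{faces}}\,u^{\#\text{contacts}}.
\]
Then \eqref{eq:weight} is $x^{-2n}y^{\#\text{visits}}$ times the product of the weights of the beads.

We describe beads by Galton--Watson trees, in the spirit of the looptree decomposition of \cite{CK}. Let $Z'(p)=Z(p)-\mathbf 1_{p=1}$ be the weight of the non-trivial maps, and set
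\[
\pi(0)=1-\frac w2,\qquad \pi(2p-1)=wZ'(p)b^{2p-2}\quad(p\ge1).
\]
By \eqref{eq:sums}, $\pi$ is a probability distribution with mean $3w/2$. It is subcritical exactly when $u<5/3$.

A \emph{decoration} of an edge is built recursively. With probability $\pi(0)$ the edge is declared a walk edge. With probability $\pi(2p-1)$ we glue onto it a copy of $\Di_p$ conditioned to be non-trivial, and we decorate the $2p-1$ other boundary edges of this copy independently. The \emph{length} of a decoration is its number of walk edges. Its mean is $(1-w/2)/(1-3w/2)=\m$.

\begin{lemma}\label{lem:bead}
The measure on beads is obtained as follows. Choose $k,m\ge1$, with $k+m=2p$ even, according to the weight $Z(p)b^{2p}$. Take a copy of $\Di_p$, called the \emph{core}, and decorate its first $k$ boundary edges independently. In particular the total weight of beads is $5/9$.
\end{lemma}

\begin{proof}
Expand $u^{\#\text{contacts}}$ by marking a subset of the contacts, with a weight $w$ for each mark. Marked edges do not cross, so they cut the bead into quadrangulations with simple boundaries. The one adjacent to the wall is the core; it is trivial if the wall is a single marked edge. The others are non-trivial and otherwise arbitrary, and they form $k$ plane trees whose leaves are the walk edges.

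In a finite tree, the sum over the vertices of (number of children $-1$) equals $-1$. Hence the weight of each tree of maps is $b$ times its probability as a decoration. The total weight follows from \eqref{eq:sums}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:line}}

Let $L(n)$ be the weight of the beads with $\ell=n$. Then
\[
L(n)=\sum_{k\ge1}K(k)\,\P(S_k=n),\qquad K(k)=\sum_{p>k/2}Z(p)b^{2p}\sim ck^{-3/2},
\]
where $S_k$ is the total length of $k$ independent decorations.

Observe the \L ukasiewicz path of the forest each time it has just passed a leaf. This gives a random walk $(Y_n)$ with steps at least $-1$ and drift $-1/\m$. A step is $-1$ plus a geometric sum of variables with local tails $O(j^{-5/2})$, so $\P(Y_1=j)=O(j^{-5/2})$. Since $S_k$ is the hitting time of $-k$, Kemperman's formula gives
\begin{equation}\label{eq:kemperman}
L(n)=\frac1n\sum_{k\ge1}kK(k)\,\P(Y_n=-k).
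\end{equation}

For $k\le n/(2\m)$ we have $\P(Y_n=-k)=O(n^{-3/2})$. Indeed, the paths with a step larger than $\delta n$ contribute at most $n\sup_{j>\delta n}\P(Y_1=j)$, and for small $\delta$ the others contribute $O(n^{-2})$ by the Fuk--Nagaev inequality. These values of $k$ thus contribute $O(n^{-2})$ to \eqref{eq:kemperman}. Applying the law of large numbers to the remaining terms, we get
\[
L(n)\sim c\sqrt{\m}\,n^{-3/2}.
\]

The same computation with $K(k+i)$ in place of $K(k)$ shows that, in a bead with $\ell=n\to\infty$, the first $i$ decorations are asymptotically independent and unconditioned. Moreover $k$ and $m$ tend to infinity in probability. By (H3), such a bead converges locally to the \emph{infinite bead}, which is $\HP$ with independent decorations on one half of its boundary.

The right side of the walk is a homogeneous pinning model with inter-arrival weights $yL(\ell)$, of total mass $5y/9$ and tail exponent $3/2$. The three regimes for the number of visits are classical \cite[Chapter 2]{Gi}. So are the asymptotics of the partition function, a constant times $L(n)$ for $y<9/5$ and a constant times $n^{-1/2}$ for $y=9/5$. They give the following local limits for the right side:
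\begin{itemize}
\item for $y=9/5$, an infinite chain of independent beads, each distributed as the normalized measure of Lemma~\ref{lem:bead};
\item for $y<9/5$, a geometric number of such beads followed by an infinite bead.
\end{itemize}
Gluing this chain to an independent infinite bead on the left gives $\Q_\infty^{u,y}$. Each ball of the glued map involves a finite part of either side, so local convergence passes through the gluing. \qed

\begin{rem}
For $u<5/3$ and $y\le9/5$, the total weight \eqref{eq:weight} has exponential growth rate $x^{-2}=18/(3-u)^2$. For $5/3<u<3$, formula \eqref{eq:kemperman} still holds, but $Y$ has positive drift and the growth rate is strictly smaller than this expression. So $u=5/3$ is a true phase transition.
\end{rem}

\section{The conformal structure of the cores}

From now on $u$ and $y$ are as in Theorem~\ref{thm:main}, and all quantum surfaces have parameter $\gamma=\sqrt{8/3}$. The graph distance $d$ is extended to points of a surface by using a nearest vertex.

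\subsection{The limiting pieces}\label{sec:pieces}

Let $\mathcal C=(h,\eta)$ be the wedge and the curve of Theorem~\ref{thm:main}. We call the components $\Omega_i$ of $\HH\setminus\eta$ the \emph{pieces}, and $\Omega_0$ is the left one. Each is a Jordan domain in the Riemann sphere, bounded by an arc of $\eta$ and an interval of $\R$ which meet at two \emph{tips}. Fix conformal maps $\varphi_i:\HH\to\Omega_i$ sending $0$ and $\infty$ to the tips. Let $D_i$ be the quantum metric of the $i$-th piece in this coordinate, extended to the boundary. We recall the following.

\begin{enumerate}
\item[(Q1)] The two sides of $\eta$ are independent quantum wedges, and their boundary lengths agree along $\eta$ \cite{Sh}, \cite[Theorem 1.2]{DMS}. The left one has weight $2$. The right one has weight $2$ if $y<9/5$, and weight $2/3$ if $y=9/5$. The wedge of weight $2/3$ is a Poissonian chain of quantum disks, whose two side lengths have intensity $(\ell+\ell')^{-5/2}d\ell\, d\ell'$ \cite{DMS,AHS}.
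\item[(Q2)] As metric measure spaces with a parametrized boundary, the wedge of weight $2$ is the Brownian half-plane and the quantum disk is the Brownian disk \cite{MS,GM1}. They are the scaling limits of $\HP$ and $\Di_p$ in the (local) Gromov--Hausdorff--Prokhorov--uniform topology \cite{GM1,GM2}.
\item[(Q3)] On compact subsets of $\overline\HH\setminus\{0\}$, the metric and the boundary length of each of these surfaces are almost surely bi-H\"older with respect to the Euclidean ones; see \cite{HM} for the metric and \cite{AJKS} for the length. The same holds for the metric of $h$.
\end{enumerate}

The map $\varphi_i$ does not increase quantum distances. By (Q3) it is therefore H\"older continuous near every boundary point other than $0$ and $\infty$.

In $\Q^{u,y}_\infty$ the decorations are independent of the cores. When $y=9/5$, the side lengths $(k,m)$ of the successive right cores are independent, with probabilities equivalent to $c(k+m)^{-5/2}$ for even $k+m$. Their rescaled partial sums thus converge to the subordinator of (Q1). For each $n$ we may then couple $\Q_\infty^{u,y}$ with $\mathcal C$ so that each piece $\Omega_i$ is matched with a core, together with a map $\iota_{n,i}$ from the surface of that core to $\overline\HH\cup\{\infty\}$. The following hold in probability, at distances $O(\sqrt n)$ from the root of the core:
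\begin{itemize}
\item $n^{-1/2}d(z,z')-D_i(\iota_{n,i}z,\iota_{n,i}z')\to0$ uniformly, for a suitable normalization of the quantum metric;
\item the rescaled area measure is pushed forward to the quantum area;
\item the edge with index $nt$ along a wall is sent asymptotically to the point of that wall at quantum length $t$ from $0$. The same is true of the core edges facing the walk, counted separately on either side, with $\eta$ in place of the wall.
\end{itemize}
By the law of large numbers, step number $\m nt$ of the walk belongs to the decoration of a core edge with index $nt+o(n)$.

\subsection{Two inputs}

\begin{known}[\cite{OAI,Le}]\label{thm:A}
Let $Q_N$ be a uniform quadrangulation of the sphere with $N$ faces. There are conformal homeomorphisms $F_N$ from its surface to $\widehat\CC$, a constant $c>0$, and a coupling with the unit-area quantum sphere $(\widehat\CC,D',\mu')$ with the following properties. In probability, the image of the normalized area converges to $\mu'$, and
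\[
\sup_{z,z'}\big|cN^{-1/4}d(z,z')-D'(F_Nz,F_Nz')\big|\to0 .
\]
\end{known}

This is the case $q=1$ of \cite[Theorem 1.1]{OAI}, which includes the vanishing of the mesh. That theorem is stated for the flag triangulation of a uniform map with $N$ edges, which under Tutte's bijection is exactly the surface of $Q_N$. The graph distances of the two maps differ uniformly by $o(N^{1/4})$ in probability, by \cite{Le}.

\begin{known}[{\cite[Theorem 1.1]{GMS}}]\label{thm:B}
On the Brownian sphere, disk or half-plane, take the Voronoi tessellation of a Poisson process with intensity $\lambda$ times the area. As $\lambda\to\infty$, the conditional law given the surface of the simple random walk on the cells converges in probability, modulo time change, to Brownian motion in the conformal coordinate. The convergence is uniform over starting points in a compact set.
\end{known}

\begin{lemma}\label{lem:rigid}
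Couple in any way two quantum surfaces, each with a law absolutely continuous with respect to one of those in Theorem~\ref{thm:B}. Let $\psi$ be a random homeomorphism between connected open subsets of their interiors which, locally, multiplies distances and areas by two random constants. Then $\psi$ is almost surely conformal or anticonformal.
\end{lemma}

\begin{proof}
Take $\log\lambda$ uniform on $[k,2k]$, independently of everything else. Given the surfaces and $\psi$, multiplying $\lambda$ by the ratio of areas changes its law by $o(1)$ in total variation as $k\to\infty$. So Theorem~\ref{thm:B} applies on both surfaces to Poisson processes that correspond under $\psi$. The cells are small, hence the two walks correspond until they leave any given compact part of the domain.

In the limit, $\psi$ sends Brownian motion stopped on leaving a small disc to a time-changed Brownian motion. Thus $\psi$ and $\psi^2$ have the mean value property. This gives $\Delta\psi=0$ and $\partial\psi\,\bar\partial\psi=0$, and one of the two factors must vanish identically.
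\end{proof}

\subsection{Charts}

We now transfer Theorem~\ref{thm:A} to the cores, by finding them inside the sphere.

\begin{lemma}[Planting a core]\label{lem:plant}
For every $\eps>0$ there is $C$ with the following property. For large $p$, one can realize $\Di_p$ as a submap of a random quadrangulation $Q$ of the sphere so that, on an event of probability at least $1-\eps$, the law of $Q$ is at most $C$ times that of $Q_N$, with $N$ uniform on $[p^2/C,Cp^2]$.
\end{lemma}

\begin{proof}
Run a deterministic peeling algorithm on the uniform infinite planar quadrangulation, filling in finite holes. The half-perimeter increases by at most one at each step and is unbounded. Stop when it first equals $p$. Each possible explored map $\mathfrak e$ has probability $12^{-|\mathfrak e|}C_p/C_1$, where $|\cdot|$ counts faces, and $|\mathfrak e|/p^2$ is tight by \cite{CLG}. Fill the hole with an independent copy of $\Di_p$ to obtain $Q$.

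For large $B$, the event $\{|\Di_p|\ge p^2/B,\ |Q|\le Bp^2\}$ has probability at least $1-\eps$. The map $Q$ and any one face of $\Di_p$ determine $\mathfrak e$: run the algorithm, and always keep the component containing that face unexplored. So different decompositions of one map have face-disjoint holes, and at most $B^2$ of them are compatible with our event. On that event, a given map with $N$ faces therefore has probability at most $B^212^{-N}C_p/(C_1Z(p))=O(p^312^{-N})$. There are $O(12^Np^{-5})$ maps with $N$ faces, and the lemma follows.
\end{proof}

\begin{proposition}[Charts]\label{prop:charts}
For each piece $i$ there are injective holomorphic maps $\chi_{n,i}$, from open sets exhausting $\HH$ into the interior of the corresponding core, such that $\iota_{n,i}\circ\chi_{n,i}\to\mathrm{id}$ locally uniformly, in probability. Moreover, if $F\subset\HH$ is compact and $F'$ is a compact neighbourhood of $F$, then $\iota_{n,i}^{-1}(F)\subset\chi_{n,i}(F')$ with probability tending to one.
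\end{proposition}

\begin{proof}
We drop the index $i$. By a diagonal argument it suffices to construct $\chi_n$ on a fixed large domain $U\Subset\HH$, outside an event of arbitrarily small probability.

If the core is finite, we plant it in a sphere by Lemma~\ref{lem:plant}. If it is $\HP$, we first use (H3) to place its ball of radius $B\sqrt n$ inside some $\Di_p$ with $p$ of order $n$, and then plant $\Di_p$. Here $B$ is chosen so that the limiting ball of radius $B/2$ is very likely to contain a half-disc containing $U$. In both cases we condition on the good event. The errors in Theorem~\ref{thm:A} still tend to zero in probability, because densities are bounded.

Pass to a subsequence along which the two quantum surfaces, the ratio $N/n^2$ and the closure of the set
\[
\{(\iota_n(z),F_N(z)): z\text{ in the planted map}\}
\]
converge jointly in distribution, and use Skorokhod's representation. Distances in the planted map are at least those in the sphere. The two agree when one of them is smaller than the distance from an endpoint to the boundary of the planted map. Hence the limiting set is the graph of a continuous map $\psi$. On the interior, $\psi$ is injective and sends small balls onto balls, multiplying distances and areas by constants. By Lemma~\ref{lem:rigid} it is conformal or anticonformal on $U$.

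Set $\chi_n=F_N^{-1}\circ\psi$. Given $z\in U$, choose $z'$ in the core with $\iota_n(z')$ close to $z$. Then $F_N(z')$ is close to $\psi(z)$, so $\chi_n(z)$ is at graph distance $o(\sqrt n)$ from $z'$, uniformly in $z$. Since $z'$ is far from the boundary, $\chi_n(z)$ lies in the core and $\iota_n\chi_n(z)\to z$. Conversely, if $\iota_n(z')\in F$ and $F'\subset U$, then $F_N(z')\in\psi(F')$ for large $n$.

It remains to check the orientation. Draw three disjoint arcs from a point of $U$ to three boundary points, and take $U$ large enough to contain all but short final portions of them. Map the parts in $U$ by $\chi_n$, and extend them by graph geodesics to the corresponding boundary vertices. Each extension stays close to its own endpoint, so the three legs remain disjoint. Their cyclic order at the centre is then that of their endpoints, in the core as in $\HH$. Thus $\chi_n$ preserves orientation.
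\end{proof}

\section{Crossing the seams}

Let $\Sigma$ be the surface obtained by gluing $\Q^{u,y}_\infty$ to its mirror image along the boundary. It has four \emph{seams}: the walk, its mirror image and the two walls. In this section we show that they can be crossed at bounded cost in most places.

For a holomorphic function $g$ on an open subset $R$ of a Riemann surface, write $\En(g,R)=\int_R|g'|^2$. For $a,a'\in R$, let $\cost(a,a';R)$ be the infimum of the numbers $M$ with this property: for every holomorphic $g$ on $R$, some path from $a$ to $a'$ in $R$ has an image of diameter at most $M\En(g,R)^{1/2}$. The cost is finite when $R$ is connected, by Cauchy's estimate along a fixed path.

\begin{lemma}\label{lem:two}
Let $R_1,R_2\subset R$ be disjoint open sets, and let $a_k,a'_k\in R_k$. Suppose that, for $k=1,2$,
\[
\cost(a,a_k;R)\le M_0,\qquad \cost(a_k,a_k';R_k)\le M,\qquad \cost(a_k',a';R)\le M_0 .
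\]
Then $\cost(a,a';R)\le 2M_0+M/\sqrt2$.
\end{lemma}

\begin{proof}
Given $g$, choose $k$ with $\En(g,R_k)\le\frac12\En(g,R)$ and concatenate the three paths.
\end{proof}

\subsection{The stationary seam}

We first work with two model surfaces, whose seam edges are indexed by $\mathbb Z$.
\begin{itemize}
\item For the walk, take two independent copies of $\HP$ and decorate all their boundary edges. On each side, the decoration containing edge $0$ is biased by its length and $0$ is uniform in it. Glue the walk edges having the same index.
\item For a wall, glue an undecorated copy of $\HP$ to its mirror image.
\end{itemize}
Both laws are invariant under shifts of the index. On each side, the seam edge $j$ belongs to the decoration of one core edge $e(j)$. Distances and balls are always taken within the cores.

Fix $A\ge3$. The \emph{region} $R(j,r)$ is the interior of the union of the two balls $\Ball_{Ar}(e(j))$ and of the decorations of the boundary edges they contain. It is connected. On each side, choose a vertex within distance $r$ of $e(j)$ which is as far as possible from the boundary of the core. The \emph{anchor} on that side is the centre of a face incident to this vertex. Ties are broken by a rule depending only on the ball. We write $a^\pm(j,r)$ for the two anchors and put
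\[
X(j,r)=\cost\big(a^+(j,r),a^-(j,r);R(j,r)\big).
\]
Given $W$, we say that $j$ is \emph{confined} if the decorations of all boundary edges in the two balls $\Ball_{3Ar}(e(j))$ contain only seam edges with index within $Wr^2$ of $j$. Two confined edges more than $Wr^2$ apart have disjoint regions, for $r\ge1$.

\begin{lemma}[Decoupling]\label{lem:decouple}
For all $A$ and $\eps>0$ there is $W$ such that, for large $r$, the edge $0$ is confined with probability at least $1-\eps$. Moreover, for $|j|\ge3Wr^2$, the law of $(X(0,r),X(j,r))$ is within $\eps$ in total variation of the product of its marginals.
\end{lemma}

\begin{proof}
By (H2), outside an event of small probability, the hulls of radius $3Ar$ meet the boundary only within $Cr^2$ core edges of their centres. For large $W$, the law of large numbers places the decorations of these edges within $Wr^2$ of the central seam edge. This gives confinement.

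On each side, the decorations form a stationary aperiodic renewal process with finite mean. By the renewal theorem, those meeting the window of radius $Wr^2$ around $0$ and those meeting the window around $j$ are asymptotically independent.

Now condition on all the decorations and reveal the hull around $e(0)$ in one core. By (H1), its complement, rooted at $e(j)$, is an independent copy of $\HP$. By (H2), the hull around $e(j)$ in this copy is unlikely to touch the first hull. When it does not, it is also the hull around $e(j)$ in the original core. The two cores are independent or are mirror images, and $X$ is a function of the hulls and of their decorations. The lemma follows.
\end{proof}

\subsection{One crossing}

\begin{proposition}\label{prop:one}
For every $\eps>0$ there are $A$, $M$ and integers $K,r_0$ such that, for both stationary seams,
\[
\P\big(X(0,r_0K^k)>M\big)\le\eps\qquad\text{for all }k\ge0.
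\]
\end{proposition}

\begin{proof}
We may assume $\eps\le1/6$. Put $\delta=\eps/20$. We compare the edge $0$ at scale $r$ with its three \emph{children}, the edges $j\in\{-r^2,0,r^2\}$ at scale $r/K$. The order in which the constants are chosen matters.

\emph{Choice of $A$.} Divide distances by $r$. On each side the core converges to a Brownian half-plane, and the three edges $e(j)$ converge to three boundary points. The closed metric balls of radius $2$ around these points lie in some Euclidean half-disc $U$. We choose $A$ so that, with probability larger than $1-\delta$, on both sides $U$ lies in the metric ball of radius $A-2$ around the root. For any $K\ge A$ and large $r$, the regions of the children are then contained in $R(0,r)$ with probability at least $1-\delta$.

\emph{Choice of $K$.} Take $W$ from Lemma~\ref{lem:decouple}, for $A$ and $\delta$, and choose $K\ge A$ with $K^2\ge3W$. For large $r$, the three regions are pairwise disjoint with probability at least $1-3\delta$. The three costs are pairwise independent up to an error $\delta$.

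\emph{Choice of $M_0$ and $r_0$.} In the Brownian half-plane, a ball of radius $1/K$ around a boundary point contains interior points. So, on each side, the anchors of the parent and of the children are asymptotically confined to a compact subset of the open half-disc $U$. By Proposition~\ref{prop:charts}, applied to $\HP$ with $n=r^2$, they lie in one chart. We may take the domain of this chart to be convex and compactly contained in $U$, so that its image lies in $R(0,r)$. Apply Cauchy's estimate along straight segments in the chart. This gives $M_0$ such that, for large $r$, with probability at least $1-2\delta$,
\[
\cost\big(a^\pm(0,r),a^\pm(j,r/K);R(0,r)\big)\le M_0
\]
for both signs and all three children. Let $r_0$ be so large that all the above estimates hold for $r\ge r_0K$.

\emph{Choice of $M$.} Since $X(0,r_0)$ is finite, there is $M\ge7M_0$ with $\P(X(0,r_0)>M)\le\eps$.

Let $p_k=\P(X(0,r_0K^k)>M)$. Suppose that the events above hold and that at least two children have cost at most $M$. By Lemma~\ref{lem:two}, the parent then has cost at most $2M_0+M/\sqrt2\le M$. Therefore
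\[
p_{k+1}\le6\delta+3(p_k^2+\delta).
\]
If $p_k\le\eps$, the right-hand side is at most $9\eps/20+\eps/2\le\eps$, and we conclude by induction.
\end{proof}

\subsection{Crossings in $\Sigma$}

Regions, anchors and costs are defined in $\Sigma$ in the same way. Confinement now also requires that the two balls contain no boundary edge facing another seam. Given $r$, call a seam edge \emph{good} if it is confined, if $X(j,r)\le M$, and if both anchors are at distance at least $cr$ from the boundaries of their cores.

\begin{cor}\label{cor:good}
For all $T,\eps>0$ there are $A,W,M,K,c$ with the following property. For all small $\delta$, and then all large $n$, there is $r\in[\delta\sqrt n/K,\delta\sqrt n]$ for which the expected number of edges that are not good, among the first $Tn$ of each seam, is at most $\eps n$.
\end{cor}

\begin{proof}
Take $r$ of the form $r_0K^k$. In the stationary seam, an edge is good with probability as close to one as we wish. This follows from Proposition~\ref{prop:one}, Lemma~\ref{lem:decouple} and, for the depth of the anchors, (Q2).

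Fix $t>0$ and consider the edge $\lfloor tn\rfloor$ of a seam of $\Sigma$. A stable subordinator does not hit a given point. So, on each side, this edge faces a core that is infinite or has perimeter of order $n$, and it is at a boundary distance of order $n$ from the tips. By (H1), (H3) and the renewal theorem, the balls of radius $3Ar$ and their decorations have nearly the same law as in the stationary seam. The total variation distance tends to $0$ when $n\to\infty$ and then $\delta\to0$. It remains to integrate over $t$.
\end{proof}

\section{Welding and the scaling limit}

\subsection{Removing a seam}

This subsection is deterministic. Let $f$ be holomorphic with finite energy in a half-disc of $\HH$. Call a point $x$ of the open diameter \emph{tame} if
\[
\En\big(f,B(x,r)\cap\HH\big)\le(\log 1/r)^{-4}\quad\text{for all small }r .
\]
By Vitali's covering lemma, the other points form a set of Hausdorff dimension zero. At a tame point, $|f'(z)|\le C(\log1/r)^{-2}/\operatorname{Im}z$ on $B(x,2r)$. Integrating vertically shows that $f$ has a vertical limit $f^*(x)$. Integrating from $z$ up to height $r$ and then horizontally shows that, for every $B$,
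\begin{equation}\label{eq:tangential}
\sup\big\{|f(z)-f^*(x)|:\ |z-x|\le r,\ \operatorname{Im}z\ge r^B\big\}\xrightarrow[r\to0]{}0 .
\end{equation}

\begin{lemma}\label{lem:remove}
Let $\Omega_\pm$ be disjoint Jordan domains which share a boundary arc $(\zeta(t))_{t\in I}$, with $I$ an open interval, and which together with this arc form a neighbourhood of it. Let $\varphi_\pm:\HH\to\Omega_\pm$ be conformal, and write $\zeta(t)=\varphi_\pm(x_\pm(t))$. Assume that the functions $x_\pm$ are locally bi-H\"older, and that $\varphi_\pm$ is locally H\"older near $x_\pm(I)$.

Let $g$ be holomorphic, bounded and of finite energy on both sides of the arc, and put $f_\pm=g\circ\varphi_\pm$. If $f_+^*(x_+(t))=f_-^*(x_-(t))$ for almost every $t$, then $g$ extends holomorphically across the arc.
\end{lemma}

\begin{proof}
The statement is local, so we work near a compact subarc. We omit the sign when both sides are treated alike. Let $\alpha$ be a common H\"older exponent. For a small closed dyadic interval $J$, let $\omega(J)$ and $\ell(J)$ be $|J|$ times the suprema of $|f'|$ and of $|\varphi'|$ on $J\times[|J|/2,|J|]$. Then $\sum_J\omega(J)^2<\infty$.

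\emph{Step 1: the boundary values agree at every time $t$ that is tame on both sides.} Let $v=\delta^B$ with $B>1/\alpha$. By \eqref{eq:tangential}, $f(x(s)+iv)\to f^*(x(t))$ as $\delta\to0$, uniformly for $s\in[t,t+\delta]$. On the other hand, Cauchy--Schwarz at each dyadic level gives
\begin{align*}
\frac1\delta\int_t^{t+\delta}\big|f^*(x(s))-f(x(s)+iv)\big|\,ds
&\le\frac1\delta\sum_{|J|\le2v}\omega(J)\,\big|x^{-1}(J)\cap[t,t+\delta]\big|\\
&\le C\delta^{-1/2}v^{\alpha/2}\longrightarrow0 .
\end{align*}
So $f^*(x(t))$ is the limit of the averages of $f^*\circ x$ on $[t,t+\delta]$. These averages are the same on both sides.

\emph{Step 2: shadows.} The rest of the proof follows the method of \cite{JS}. The \emph{shadow} of $J$ is $\varphi(J\times[0,|J|])$, and we write $s(J)$ for its diameter. On a H\"older domain the quasihyperbolic distance is exponentially integrable \cite{SS}. Applied to the image of a half-disc, this says that $|\varphi'|^2(\operatorname{Im}z)^{-\beta}$ is locally integrable for some $\beta>0$. Hence $\sum_{|J|=2^{-k}}\ell(J)^2\le C2^{-\beta k}$. For $|J|=2^{-k}$ we have
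\[
s(J)\le C\sum_{l\ge k}\max\{\ell(J'):J'\subset J,\ |J'|=2^{-l}\},
\]
so Minkowski's inequality gives $\sum_Js(J)^2<\infty$. In particular the arc has zero area, and $\sum_J\omega(J)s(J)<\infty$.

\emph{Step 3: absolute continuity on lines.} For a horizontal line $\Lambda$, let $\mathcal J$ be the set of dyadic intervals, on either side, whose shadow meets $\Lambda$. Almost every $\Lambda$ has three properties:
\begin{itemize}
\item $\sum_{J\in\mathcal J}\omega(J)<\infty$, by Step 2;
\item $g'$ is integrable on $\Lambda$ off the arc;
\item $\Lambda$ meets the arc only at times that are tame on both sides, since the image of the other times has dimension zero.
\end{itemize}
At the points where $\Lambda$ meets the arc, define $g$ as the common value from Step 1.

Put $\tau(J)=\sum_{J'\in\mathcal J,\,J'\subset J}\omega(J')$. Suppose that $z\in J\times[0,|J|]$ and $\varphi(z)\in\Lambda$. The vertical segment from $z$ to the top of this square is covered by boxes $J'\times[|J'|/2,|J'|]$ with $J'\in\mathcal J$ and $J'\subset J$. So $g$ oscillates by at most $C\tau(J)$ on the intersection of $\Lambda$ with the shadow of $J$. Moreover $\sum_{|J|=2^{-k}}\tau(J)\to0$.

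At each level, the shadows containing a given point of the arc cover a neighbourhood of that point. It follows that $g$ is continuous on $\Lambda$, and that the image under $g$ of the intersection of $\Lambda$ with the arc has zero length. The increments of $g$ along $\Lambda$ are then bounded by the integral of $|g'|$, so $g$ is absolutely continuous on $\Lambda$.

The same holds for vertical lines. Thus $g$ is locally in $W^{1,2}$, with $\bar\partial g=0$ almost everywhere, and Weyl's lemma applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

The surface $\Sigma$ is simply connected and not compact. There is thus a conformal map $\Phi$ from $\Sigma$ onto $\CC$ or onto a disc centred at $0$, which sends $\W_0$ to $0$, the left wall to the negative axis, and the mirror symmetry to complex conjugation. Let $\Phi_n$ be the positive multiple of $\Phi$ that sends the $n$-th vertex of the left wall to $-1$. We exclude the disc at the end of the proof.

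We use the coupling of Section~\ref{sec:pieces}, and we add the mirror images to the list of pieces. The pieces are now the components of $\CC\setminus S$, where $S=\eta\cup\bar\eta\cup\R$. \emph{Time} $t$ refers to index $\m nt$ on the walk and on its mirror image, and to index $nt$ on the walls.

\medskip
\emph{Step 1: normalization.} Fix $z_0\in\HH$ with $\operatorname{Im}z_0=1$. Let $g_n=G_n\circ\Phi_n$, where $G_n$ is the M\"obius map for which
\begin{equation}\label{eq:norm}
g_n\circ\chi_{n,0}(z)=\frac1{z-z_0}+O(z-z_0).
\end{equation}
By the classical covering theorem for univalent functions, the image of $B(z_0,1/2)$ under this map contains all points of modulus larger than $4$. Since $g_n$ is injective, outside $\chi_{n,0}(B(z_0,1/2))$ it is bounded by $4$ and has energy at most $16\pi$. In particular, for each $i$ the functions $g_n\circ\chi_{n,i}$ form a normal family.

\medskip
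\emph{Step 2: short crossings.} Almost every time $t$ on a seam corresponds to a point of $S$ lying between two pieces. Let $x_\pm(t)$ be its coordinates in these pieces and $D_\pm$ their metrics. Consider the compact subsets of $\HH$
\[
F_\pm(t,\delta)=\{z:\ D_\pm(z,x_\pm(t))\le2\delta,\ D_\pm(z,\R)\ge c'\delta\}.
\]
An \emph{$\eps$-crossing at time $t$} is a path in $\Sigma$ with the following properties:
\begin{itemize}
\item it joins the images of $F_+(t,\delta)$ and $F_-(t,\delta)$ under the charts;
\item it crosses the seam an odd number of times, always at times within $\eps$ of $t$, and it meets no other seam;
\item its image under $g_n$ has diameter at most $\eps$.
\end{itemize}
We claim:
\begin{quote}
$(*)$ For all $T,\eps$ there is $c'>0$ such that, for small $\delta$ and then large $n$, with probability at least $1-\eps$, each seam has an $\eps$-crossing at all times in $[0,T]$ outside a set of measure $\eps$.
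\end{quote}
Apply Corollary~\ref{cor:good} and Markov's inequality. For small $\delta$, the regions are unlikely to meet $\chi_{n,0}(B(z_0,1/2))$. By confinement, each face belongs to the regions of $O(r^2)$ good edges. So only $O(r^2)=O(\delta^2n)$ good edges have a region in which $g_n$ has energy larger than $(\eps/2M)^2$. At every other good edge, the two anchors are joined within the region by a path whose image has diameter less than $\eps$. We may take this path transversal to the seam. It goes from one side to the other, so it crosses an odd number of times, and confinement keeps the crossings close to $t$. Proposition~\ref{prop:charts} places its endpoints as required, with $c'=c/(2K)$. This proves $(*)$.

\medskip
\emph{Step 3: the limit away from the seams.} Along a subsequence, $(\mathcal C,(g_n\circ\chi_{n,i})_i)$ converges in distribution to some $(\mathcal C,(f_i)_i)$. Define $g=f_i\circ\varphi_i^{-1}$ on $\Omega_i$. This function is meromorphic on $\CC\setminus S$ and has one simple pole. Away from the pole it is bounded and has finite energy.

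For a time $t$ on a seam, let $J(t,\delta)$ be the minimum of $1$ and the distance between the sets $f_+(F_+(t,\delta))$ and $f_-(F_-(t,\delta))$. It equals $1$ if one of them is empty. The integral $\int_0^TJ(t,\delta)\,dt$ is measurable in $\mathcal C$ and continuous in $(f_i)$. Since the law of $\mathcal C$ does not depend on $n$, its expectation passes to the limit. By $(*)$,
\[
\E\int_0^TJ(t,\delta)\,dt\le(2T+1)\eps\qquad\text{for all small }\delta .
\]
By (Q3), the sets $F_\pm(t,\delta)$ approach $x_\pm(t)$ in the manner allowed by \eqref{eq:tangential}, and almost every $t$ is tame on both sides. Let $\delta\to0$, using Fatou's lemma, and then let $\eps\to0$. We find that, almost surely, $f_+^*(x_+(t))=f_-^*(x_-(t))$ for almost every $t$.

By Lemma~\ref{lem:remove}, $g$ extends across $S\setminus(\eta\cap\R)$. The closed set $\eta\cap\R$ has zero length \cite{MW}, so it is removable for bounded holomorphic functions by Painlev\'e's theorem. So is the point $\infty$. Hence $g$ is a M\"obius map, and by \eqref{eq:norm} it is determined by $\mathcal C$. It follows that, along the full sequence,
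\begin{equation}\label{eq:bulk}
g_n\circ\chi_{n,i}\to g\circ\varphi_i\quad\text{locally uniformly, in probability, for every }i .
\end{equation}

\medskip
\emph{Step 4: the limit on the walk.} Extend $\eta$ to negative times by following the negative axis at unit quantum speed. Together with $\infty$ it now traces the Jordan curve $\partial\Omega_0$. Let $\lambda_n(t)$ be the point at time $t$ on the walk if $t\ge0$, and the point at time $|t|$ on the left wall if $t<0$. We claim that, for the spherical metric,
\begin{equation}\label{eq:unif}
\sup_{t\in\R}\operatorname{dist}\big(g_n(\lambda_n(t)),g(\eta(t))\big)\to0\quad\text{in probability.}
\end{equation}

Cover $\partial\Omega_0$ by the interiors of finitely many arcs of small spherical diameter, with endpoints outside $[0,\infty]$. Near each such arc $\beta$ we draw a closed curve $\sigma$ of small diameter. It will cross $S$ finitely many times, never at a point of $\eta\cap[0,\infty]$, and cross $\partial\Omega_0$ only at the two endpoints of $\beta$. Begin with a crosscut of $\Omega_0$ that stays close to $\beta$ and has the same endpoints.
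\begin{itemize}
\item If $\beta$ avoids $[0,\infty]$, there is a single piece on its other side. Close the curve by a crosscut of that piece.
\item Otherwise, each endpoint of $\beta$ in $\HH$ lies on a right piece, and $\beta$ follows the boundary of that piece up to a tip. Continue inside the piece, close to $\beta$, to a point of the wall near the tip. This gives a path from $\R$ to $\R$, which we close by its mirror image.
\end{itemize}

By $(*)$, with probability close to one there are $\eps$-crossings arbitrarily near each point where $\sigma$ meets $S$. Join their endpoints by the images under the charts of paths close to the crosscuts. These paths can be taken in compact sets that do not depend on $n$. We obtain a closed curve $\sigma_n$ in $\Sigma$. By \eqref{eq:bulk}, $g_n(\sigma_n)$ lies in a small disc $\Delta$ containing $g(\beta)$.

The curve $\sigma_n$ crosses $\lambda_n$ an odd number of times near each endpoint of $\beta$, and nowhere else. Away from these endpoints, the points of $\lambda_n$ at times inside $\beta$ and those at times outside $\beta$ therefore have different winding numbers modulo $2$ with respect to $\sigma_n$. As $g_n$ is injective, the same is true of their images with respect to $g_n(\sigma_n)$.

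All points outside $\Delta$ have the same parity. This is the parity of the times outside $\beta$: an $\eps$-crossing far from $\beta$ meets $\lambda_n$ at a point whose image lies outside $\Delta$, by \eqref{eq:bulk}. So $g_n(\lambda_n(t))\in\Delta$ for all times $t$ inside $\beta$ and away from its endpoints. This proves \eqref{eq:unif}.

\medskip
\emph{Step 5: conclusion.} The set $\widehat\CC\setminus g_n(\Sigma)$ is connected. It contains $G_n(\infty)$ and the limit points of $g_n(\lambda_n(t))$ as $t\to\infty$. Applying Step 4 to an arc around $\infty$, we see that this set lies in $\Delta$, so $G_n(\infty)\to g(\infty)$. Also $\eta(0)=0$ and $\eta(-1)=-1$, so \eqref{eq:unif} gives $G_n(0)\to g(0)$ and $G_n(-1)\to g(-1)$. Hence $G_n\to g$ in probability, and \eqref{eq:unif} becomes $\Phi_n\circ\lambda_n\to\eta$, uniformly and in probability.

Finally, on the event that $\Phi(\Sigma)$ is a disc, $\sup_t|\Phi_n(\lambda_n(t))|\to1$. Since $\eta$ is unbounded, this event has probability zero. \qed

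\begin{proof}[Proof of Corollary~\ref{cor:restriction}]
By \cite{LSW03}, an $\SLE_{8/3}(\rho)$ with force point at $0^+$ avoids a hull attached to the negative axis with probability $\Psi'(0)^{(3\rho+10)(\rho+2)/32}$. Here $\Psi$ maps the complement of the hull onto $\HH$, with $\Psi(0)=0$ and $\Psi(z)\sim z$ at infinity. For our half-disc, $\Psi(z)=z+s^2/(z+1)-s^2$, so $\Psi'(0)=1-s^2$. The exponent is $5/8$ for $\rho=0$ and $1/8$ for $\rho=-4/3$. The formula is continuous in $s$, so the probabilities converge by Theorem~\ref{thm:main}.
\end{proof}

\section{Open problems}

At $u=5/3$ the decorations become critical Galton--Watson trees in the domain of attraction of the $3/2$-stable law. In view of \cite{DS,DMS} we expect the following.

\begin{conj}
At $u=5/3$, the conformally embedded walk converges to a curve of $\SLE_6$ type.
\end{conj}

Our proof does not reach this case. A typical point of the limiting curve would no longer lie between two pieces, and both Proposition~\ref{prop:one} and Lemma~\ref{lem:remove} rely on that.

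If both walls are attractive at $y=9/5$, the two sides must be forbidden from pinching at the same vertex. This is a marginal constraint, since the times of the visits on either side have index $1/2$.

\begin{open}
Does the walk between two critical walls converge to $\SLE_{8/3}(-4/3;-4/3)$?
\end{open}

Finally, we have not studied graph distances across the seam.

\begin{open}
Does the metric convergence of \cite{GM3} extend to all $u<5/3$ and $y\le9/5$?
\end{open}

\end{document}
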